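\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{claim}{Claim}
\newtheorem*{quest}{Question}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Kb}{{\overline K}}
\newcommand{\Pb}{{\overline\Pi}}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
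\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title{Characterizing abelian varieties by their Mordell--Weil ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zarhin asked whether two abelian varieties over a number field $K$ that have the same rank over every finite extension of $K$ must be isogenous. We prove that they are $K$-isogenous if one of them is an elliptic curve, a principally polarized surface or threefold without extra endomorphisms, or the Jacobian of a hyperelliptic curve with generic Galois group. We prove that they are $\Kb$-isogenous whenever one of them has dimension at most three. The other variety is always arbitrary, and the results are unconditional.
\end{abstract}

\section{Introduction}

Let $K$ be a number field, with absolute Galois group $G_K$. By Faltings \cite{Fa}, an abelian variety $A/K$ is determined up to isogeny by its reductions. Hall and Perucca \cite{HP} showed that the orders of the reductions of the Mordell--Weil group $A(K)$ suffice, provided every non-zero abelian subvariety has positive rank. Both criteria use data at almost all primes. Whether the Mordell--Weil groups alone suffice is a question from the 1980s.

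\begin{quest}[Zarhin \cite{ZP}]
Let $A,B$ be abelian varieties over $K$ such that
\begin{equation}\label{eq:Z}
\rk A(L)=\rk B(L)\qquad\text{for every finite extension }L/K.\tag{$*$}
\end{equation}
Are $A$ and $B$ isogenous?
\end{quest}

\paragraph{Previous results.}
To our knowledge the question has been open even for two elliptic curves. The closest results replace ranks by Selmer groups. Chiu \cite{Ch} proved that two elliptic curves are $K$-isogenous if their $\ell$-Selmer ranks agree over every $L$ for all but finitely many primes $\ell$. Yu \cite{Yu} showed that the $2$-Selmer ranks of the quadratic twists of an elliptic curve determine its $2$-torsion module. Neither result applies to \eqref{eq:Z}, because a difference of Selmer ranks may come from Tate--Shafarevich groups. For elliptic curves over $\Q$, the recently announced proof of Goldfeld's conjecture \cite{OA} separates two curves having twists with opposite root numbers, but not curves whose root numbers always agree. In the other direction, Mazur and Rubin \cite{MR15} found non-isogenous elliptic curves whose quadratic twists have the same $4$-Selmer groups over every number field. Bell \cite{Be} found non-isomorphic abelian varieties with isomorphic Mordell--Weil groups over every number field, so isogeny is the right conclusion to ask for.

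\paragraph{New results.}

\begin{main}\label{A}
Let $A/K$ be one of the following:
\begin{enumerate}
\item[(i)] an elliptic curve;
\item[(ii)] a principally polarized abelian variety of dimension $2$ or $3$ with $\End_\Kb(A)=\Z$;
\item[(iii)] the Jacobian of $y^2=f(x)$, where $f\in K[x]$ is separable of degree $d\ge5$ with Galois group $S_d$ or $A_d$.
\end{enumerate}
Then every abelian variety $B/K$ satisfying \eqref{eq:Z} is $K$-isogenous to $A$.
\end{main}

For isogeny over $\Kb$ we need no assumption on endomorphisms or polarizations.

\begin{main}\label{B}
Suppose that each simple factor of $A_\Kb$ either has dimension at most $3$, or is isogenous to the Jacobian of a curve $y^p=f(x)$ for some prime $p$. Let $B/K$ be any abelian variety.
\begin{enumerate}
\item[(i)] If \eqref{eq:Z} holds, then $A$ and $B$ are isogenous over $\Kb$.
\item[(ii)] If the $G_K$-module $A(\Kb)\otimes\Q$ embeds in $B(\Kb)\otimes\Q$, then $A_\Kb$ is isogenous to an abelian subvariety of $B_\Kb$.
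\end{enumerate}
\end{main}

Both theorems come from a construction of extensions in which one abelian variety gains rank and another does not.

\begin{defn}
Let $p$ be a prime with $\mu_p\subset K$. A \emph{$p$-tower} over $K$ is a pair of finite morphisms $C\to D\to\PP^1$ of smooth projective geometrically connected $K$-curves such that:
\begin{enumerate}
\item[(T1)] $C\to D$ is the quotient by a $K$-automorphism $\sigma$ of order $p$, and the Galois closure of $K(C)/K(\PP^1)$ has $p$-power degree;
\item[(T2)] the branch points $a_1,\dots,a_r$ of $C\to\PP^1$ are $K$-rational;
\item[(T3)] $\sigma$ fixes every geometric point of $C$ above $a_1$.
\end{enumerate}
Its \emph{Prym variety} is $X=(1-\sigma)\Jac(C)$.
\end{defn}

If $k/K$ is finite and $t\in\PP^1(k)$ is not a branch point, the fibres $C_t$ and $D_t$ are spectra of products of number fields. Thus $\rk B(C_t)$ and $\rk B(D_t)$ are sums of ranks of $B$ over number fields.

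\begin{main}\label{C}
Let $C\to D\to\PP^1$ be a $p$-tower over $K$ with Prym variety $X\neq0$. Let $B/K$ be an abelian variety such that $[K(B[p]):K]$ is a power of $p$. Suppose that $\Hom_{\F_\p}(X_\p,B_\p)=0$ for one prime $\p\nmid p$ of good reduction for $X$ and $B$. Then there are a finite extension $k/K$ and infinitely many $t\in\PP^1(k)$ with
\[
\rk X(C_t)>\rk X(D_t)\qquad\text{and}\qquad \rk B(C_t)=\rk B(D_t).
\]
\end{main}

We do not settle Zarhin's question for arbitrary $A$. Our method needs a $p$-tower, and we do not know of one for a general abelian variety of dimension at least $4$.

\paragraph{Method.}
Rank growth for $X$ comes from a tautological point, so the work is in bounding the rank of $B$. As in Koymans--Pagano \cite{KP} and Zywina \cite{Zy}, we combine descent with Kai's theorem on prime values of linear forms. Those papers use a first descent. Here $X$ and $B$ may have the same $p^n$-torsion for a large $n$, so we have to control a descent of arbitrary depth.

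We choose $k$ so that its Galois group acts on all the level $p^n$ data through a single element $g$, essentially the Frobenius at $\p$. We then choose $t$ so that every Kummer class of the relevant twist of $B$ comes from the fundamental group of $\PP^1\smallsetminus\{a_1,\dots,a_r\}$. The number of such classes is controlled by the $g$-invariants of a geometric cohomology group. The hypothesis at $\p$ bounds this number independently of $n$, which forces rank zero. Sections \ref{sec:local} and \ref{sec:aux} provide the tools for eliminating all the other classes.

\section{Results used}

Besides class field theory and the Chebotarev density theorem, we use the following.

\begin{enumerate}
\item[(R1)] (Kai \cite[Proposition 13.2]{Kai}, in the numbering used in \cite{Zy}.) Let $k$ be a number field, $S_1$ a finite set of finite places, and $a_1,\dots,a_r\in\mathcal O_{k,S_1}$ distinct. Given non-empty open sets $U_v\subset k_v^2$ for $v\in S_1$, there is $(x,y)\in\mathcal O_{k,S_1}^2$ lying in every $U_v$ such that the elements $x-a_iy$ generate distinct non-zero prime ideals of $\mathcal O_{k,S_1}$.

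\item[(R2)] (Tate \cite{Ta}, Faltings \cite{Fa}, Zarhin \cite{Za85}.) Two abelian varieties over a finite field admit no non-zero homomorphism if and only if their Frobenius polynomials are coprime. Two abelian varieties over $K$ with the same Frobenius polynomials at almost all primes are $K$-isogenous. A $K$-isogeny class contains only finitely many $K$-isomorphism classes.

\item[(R3)] (Khare--Larsen \cite{KL}.) If $\Hom_\Kb(X,B)=0$, the set of primes $\p$ with $\Hom(X_\p,B_\p)\ne0$ does not have density one.

\item[(R4)] (King \cite{Ki}, Derksen--Weyman \cite{DW}; see also \cite{IQS}.) Let $\mathcal A$ be a linear space of maps between two vector spaces of the same finite dimension. If $\dim\mathcal A(N)\ge\dim N$ for every subspace $N$ of the source, then $\mathcal A\otimes \mathrm{Mat}_m$ contains an invertible map for some $m\ge1$.

This is usually stated over an algebraically closed field, and the case of $\F_p$ follows. The hypothesis persists over $\overline\F_p$, because the largest subspace maximizing $\dim N-\dim\mathcal A(N)$ is unique and hence defined over $\F_p$. The conclusion descends, because $\F_{p^j}$ embeds in $\mathrm{Mat}_j(\F_p)$.

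\item[(R5)] (Ikeda \cite{Ik}.) The Prym map from the moduli space of double covers of genus one curves branched at six points to the moduli space of $(1,1,2)$-polarized abelian threefolds is injective. Both spaces are irreducible of dimension $6$.

\item[(R6)] (Serre \cite{Se}, Zarhin \cite[Theorem 2.6]{Za02}.) In cases (ii) and (iii) of Theorem \ref{A}, the image of $G_K$ is open in $\mathrm{GSp}(V_\ell A)$ for all $\ell$. In case (ii) it equals $\mathrm{GSp}(T_\ell A)$ for all large $\ell$.
\end{enumerate}

\paragraph{Conventions.}
In Sections \ref{sec:local}--\ref{sec:C} all fields contain a fixed primitive $p$-th root of unity. We identify $H^1(L):=\Hom(G_L,\F_p)$ with $L^\times/L^{\times p}$, and regard the Hilbert symbols $(\ ,\ )_w$ as $\F_p$-valued. They are alternating when $-1$ is a local $p$-th power. ``Reciprocity'' means $\sum_w(x,y)_w=0$. At a finite place $w\nmid p$, a class is unramified exactly when its valuation is divisible by $p$. The unramified classes form a line equal to its own orthogonal complement.

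\section{The local conditions}\label{sec:local}

Let $H$ and $V$ be finite-dimensional $\F_p$-spaces, with $\dim H=2s$. Call a subspace $\Lambda\subset H\otimes V$ \emph{balanced} if
\[
d(N):=\dim\bigl(\Lambda\cap(H\otimes N)\bigr)-s\dim N\le0
\]
for every subspace $N\subset V$, with equality for $N=V$.

Let $\cB$ be the finite set of $K$-isomorphism classes in a $K$-isogeny class. Let $\Omega'/K$ be a finite, totally imaginary Galois extension over which the $p$-torsion of every member of $\cB$ is rational. Let $S$ be a finite set of places of $K$ containing those above $p$ and $\infty$. Put
\[
H=\bigoplus_{w\mid S}H^1(\Omega'_w).
\]
The usual formula for the order of $\Omega_w'^\times/\Omega_w'^{\times p}$ gives $\dim H=2s$, where $s$ is the number of places of $\Omega'$ above $S$. For $B\in\cB$ let
\[
\Lambda(B)\subset\bigoplus_{w\mid S}H^1(\Omega'_w,B[p])=H\otimes B[p]
\]
be the sum of the images of the local Kummer maps.

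\begin{lem}\label{lem:bal}
$\Lambda(B)$ is balanced for some $B\in\cB$.
\end{lem}

\begin{proof}
We use the local isogeny ratios of Cassels and Tate. For a $K$-isogeny $\eta$ of $p$-power degree, let $\eta_w$ be the induced map on $\Omega'_w$-points, and put
\[
\kappa(\eta)=\sum_{w\mid S}\log_p\frac{\#\coker\eta_w}{\#\ker\eta_w}.
\]
This is additive under composition.

Suppose $\eta$ is an endomorphism, and let $u\in K^\times$ be its determinant on the Lie algebra. Comparing Haar measures gives $\#\coker\eta_w/\#\ker\eta_w=|u|_w^{-1}$ at every place. Since $u$ is a unit away from $p$, the product formula gives $\kappa(\eta)=0$.

Suppose instead that $\eta:B\to B/N$ with $N\subset B[p]$. Then $\coker\eta_w$ is the kernel of $H^1(\Omega'_w,N)\to H^1(\Omega'_w,B)$, and $\ker\eta_w=N$. Hence $\kappa(\eta)=d(N)$. In particular $d(B[p])=\kappa([p])=0$.

We have $d(N+N')+d(N\cap N')\ge d(N)+d(N')$. So there is a unique largest subspace maximizing $d$, and by uniqueness it is $G_K$-stable. Thus if $\Lambda(B)$ is not balanced, there is a $K$-isogeny out of $B$ with $\kappa>0$. If this held for every member of the finite set $\cB$, a composite of such isogenies would be an endomorphism with $\kappa>0$, a contradiction.
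\end{proof}

\begin{lem}\label{lem:lag}
Suppose $H$ carries a non-degenerate alternating form and $\Lambda\subset H\otimes V$ is balanced. Then for some $m\ge1$ there is a Lagrangian subspace $W\subset H^m$ with $\Lambda^m\cap(W\otimes V)=0$.
\end{lem}

\begin{proof}
We may assume $V\neq0$. Let $\Lambda^\perp\subset H\otimes V^\vee$ be the annihilator of $\Lambda$. A dimension count shows that its function $d$ takes the value $d(N)$ at $N^\perp$, so it is balanced. Hence
\[
\widetilde\Lambda=\Lambda\oplus\Lambda^\perp\subset H\otimes\widetilde V,\qquad\widetilde V=V\oplus V^\vee,
\]
is balanced: for $N\subset\widetilde V$, add the inequalities for $N\cap V$ and for the image of $N$ in $V^\vee$.

Let $\mathcal A$ consist of the maps $\xi\otimes1:\widetilde\Lambda\to\widetilde V^s$ with $\xi\in\Hom(H,\F_p^s)$. For a subspace $\Lambda'\subset\widetilde\Lambda$ we have $\mathcal A(\Lambda')=N^s$, where $N$ is minimal with $\Lambda'\subset H\otimes N$. So (R4) applies. It gives $m_1\ge 1$ and a half-dimensional subspace $W_1\subset H_1:=H^{m_1}$ such that $W_1\otimes\widetilde V$ is complementary to $\widetilde\Lambda^{m_1}$. Put $\Lambda_1=\Lambda^{m_1}$. Taking annihilators in the second summand, we obtain
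\begin{equation}\label{eq:two}
\Lambda_1\cap(W_1\otimes V)=0,\qquad\Lambda_1\cap(W_1^\perp\otimes V)=0.
\end{equation}

Choose $J=J^\perp\subset\F_p^4$ for the standard dot product, for instance the span of $(1,0,a,b)$ and $(0,1,-b,a)$ with $a^2+b^2=-1$. Put $m=4m_1$, so that $H^m=H_1\otimes\F_p^4$. The subspace $H^+=H_1\otimes J$ is Lagrangian and contains $W_2=W_1\otimes J$. A Lagrangian complement to $H^+/W_2$ in $W_2^\perp/W_2$ lifts to a Lagrangian $W$ with
\[
W\cap H^+=W_1\otimes J,\qquad W\subset W_2^\perp=H^++W_1^\perp\otimes\F_p^4.
\]
An element of $\Lambda^m\cap(W\otimes V)$ vanishes modulo $H^+\otimes V$ by the second equality in \eqref{eq:two}. It then vanishes by the first.
\end{proof}

\section{Auxiliary primes}\label{sec:aux}

In this section we are given:
\begin{itemize}
\item a totally imaginary number field $k$, and a finite set $S$ of its places containing those above $p$ and $\infty$;
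\item a non-trivial cyclic $p$-extension $F'/k$, everywhere unramified and completely split at $S$;
\item the intermediate field $F$ with $[F':F]=p$, in which we assume $-1$ is a $p$-th power;
\item a set $\Sigma$ of places of $F$, consisting of one place above each place of $S$.
\end{itemize}
Put $\Delta=\Gal(F/k)$ and $H_\Sigma=\bigoplus_{w\in\Sigma}H^1(F_w)$. Let $\theta\in H^1(F)$ be a character cutting out $F'$.

\begin{prop}\label{prop:aux}
Let $W\subset H_\Sigma$ be Lagrangian. There are a finite set $P$ of primes of $k$, outside $S$ and completely split in $F'$, and uniformizers $\varpi_\ell\in k_\ell$ for $\ell\in P$, with the following property. Let $\cX\subset H^1(F)$ be the group of classes that are unramified outside $S\cup P$ and lie in the line $\langle\varpi_\ell\rangle$ at every place above each $\ell\in P$. Then:
\begin{enumerate}
\item[(a)] the image of $\cX$ in $H_\Sigma$ lies in $W$;
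\item[(b)] an element of $\cX$ that is trivial at all places above $S$ is a multiple of $\theta$.
\end{enumerate}
\end{prop}

For (a) we construct elements of $\cX$ with prescribed image in $W$. The power residue symbols between a prime and its own conjugates cannot be prescribed by the Chebotarev theorem. We cancel them by a pigeonhole argument of the kind introduced by Neukirch for embedding problems; compare \cite[Chapter IX]{NSW}.

Let $S'\supset S$ be a finite set of places of $k$ that split completely in $F'$, and let $\omega\in H_\Sigma$. Call $\pi\in F^\times$ \emph{good} if:
\begin{itemize}
\item its class is $\omega$ at $\Sigma$, and is trivial at all other places above $S'$;
\item its divisor away from $S'$ is a single prime $\fr_\pi$, lying over a prime of $k$ that splits completely in $F'$.
\end{itemize}

\begin{lem}\label{lem:spin}
There are good elements $\pi_1,\dots,\pi_{p+1}$, lying over distinct primes of $k$, whose product is a $p$-th power at $\delta\fr_{\pi_i}$ for every $i$ and every $\delta\in\Delta\smallsetminus\{1\}$.
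\end{lem}

\begin{proof}
Every ray class of $F$ contains infinitely many primes of degree one. Together with weak approximation, this gives good elements $\pi$ with $\fr_\pi$ outside any given finite set, and with prescribed non-zero residues at finitely many primes outside $S'$. Here the splitting of $\fr_\pi$ in $F'/F$ is automatic, by Artin reciprocity applied to $\pi$.

Let $\pi,\pi'$ be $\Delta$-conjugates of good elements, belonging to different primes of $F$. Put $[\pi',\pi]=(\pi',\pi)_{\fr_\pi}$. This vanishes exactly when $\pi'$ is a $p$-th power at $\fr_\pi$. Above $S'$, the classes of $\pi$ and $\pi'$ are equal or have disjoint supports, so they pair to zero. Reciprocity and transport of structure give
\begin{equation}\label{eq:sym}
[\pi',\pi]=[\pi,\pi']=[\delta\pi,\delta\pi'].
\end{equation}
The \emph{spin} of a good element $\pi$ is the function $\varsigma(\delta)=[\delta\pi,\pi]$ on $\Delta\smallsetminus\{1\}$. By \eqref{eq:sym}, $\varsigma(\delta)=\varsigma(\delta^{-1})$.

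Suppose that $p=2$ and $\delta$ has order $2$. We show that $\varsigma(\delta)=0$. Let $F^+$ be the fixed field of $\delta$, write $F=F^+(\sqrt d)$, and apply reciprocity over $F^+$ to the symbol $(\Tr\pi,-d\Nm\pi)$.

At a place split in $F$, where $\pi$ has components $x$ and $y$, the symbol is $(x+y,-xy)=(x,y)$. At the place below $\fr_\pi$ this equals $\varsigma(\delta)$. At the other split places it vanishes: above $S'$ one of $x,y$ is a square, and elsewhere both are units.

An inert place is odd, $\pi$ is a unit there, and we may take $d$ to be a unit there. The symbol vanishes if $\Tr\pi$ is a unit. Otherwise $\pi\equiv u\sqrt d$ with $u$ in the residue field of $F^+$. Then $-d\Nm\pi\equiv(du)^2$ is a square, and the symbol again vanishes. Hence $\varsigma(\delta)=0$.

For every $p$ and every spin $\varsigma$ we can therefore fix a function $\varepsilon:\Delta\smallsetminus\{1\}\to\F_p$ with
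\[
\varepsilon(\delta)+\varepsilon(\delta^{-1})=-\varsigma(\delta).
\]
Now choose good elements one at a time, over distinct primes of $k$, and sort them into lists according to spin. When choosing a new element $\pi$, impose the following conditions for every existing list $\pi_1,\dots,\pi_j$, with its function $\varepsilon$, and for every $\delta\ne1$:
\[
[\delta\pi,\pi_j]=\varepsilon(\delta),\qquad
[\delta\pi,\pi_1]=\varepsilon(\delta^{-1})\ \text{ if }j=p,\qquad
[\delta\pi,\pi_i]=0\ \text{ for the remaining }i.
\]
These are conditions on the residues of $\pi$ at distinct primes, so they can be met. There are finitely many spins, and we stop as soon as some list has $p+1$ members.

Read the indices of that list modulo $p+1$. By construction and \eqref{eq:sym}, $[\delta\pi_{i\pm1},\pi_i]=\varepsilon(\delta^{\pm1})$, and $[\delta\pi_j,\pi_i]=0$ for $j\ne i,i\pm1$. Therefore
\[
\sum_j[\delta\pi_j,\pi_i]=\varsigma(\delta)+\varepsilon(\delta)+\varepsilon(\delta^{-1})=0.
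\]
So $\prod_j\pi_j$ is a $p$-th power at $\delta^{-1}\fr_{\pi_i}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aux}]
Let $\omega_1,\dots,\omega_u$ be a basis of $W$. Apply Lemma \ref{lem:spin} to each $\omega_j$ in turn, taking for $S'$ the union of $S$ and the primes of $k$ used at earlier stages. Let $b_j$ be the resulting product. Its class at $\Sigma$ is $(p+1)\omega_j=\omega_j$. Let $P_1$ be the set of all primes of $k$ used. If $\ell\in P_1$ lies below the prime $\fr_\pi$ of a factor $\pi$ of $b_j$, let $\varpi_\ell$ be the image of $b_j$ in $F_{\fr_\pi}=k_\ell$.

Each $b_j$ lies in $\langle\varpi_\ell\rangle$ at every place above each $\ell\in P_1$. For primes from stage $j$ or earlier this holds by construction. If $\pi$ is a good element from a stage $h>j$, apply reciprocity to $(\delta b_j,\pi)$ for any $\delta\in\Delta$. The contribution of $\Sigma$ is zero, because $\omega_j$ and $\omega_h$ are orthogonal. The only other possible contribution is at $\fr_\pi$, so $\delta b_j$ is a $p$-th power there.

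Let $E$ be obtained from $F'$ by adjoining the $p$-th roots of all the $\delta b_j$. It is Galois over $k$. The $\delta b_j$ have linearly independent localizations above $S$, and $F'/k$ is split at $S$. Hence $\Gal(E/F')$ is generated by the decomposition groups above $S$.

We now lower a Selmer group by adding primes, as in \cite{MR10}. For a set $Q$ of primes equipped with uniformizers, let $\cY(Q)\subset H^1(k)$ be the finite group of classes that are trivial at $S$, lie in $\langle\varpi_\ell\rangle$ at each $\ell\in Q$, and are unramified elsewhere. Let $\theta_0\in\cY(P_1)$ cut out the degree $p$ subextension of $F'/k$. By the previous paragraph, an element of $\cY(P_1)$ that vanishes on $G_E$ factors through $\Gal(F'/k)$, so it is a multiple of $\theta_0$. By Chebotarev there is a set $P_2$ of new primes, completely split in $E$, such that evaluation at Frobenius elements is an isomorphism
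\begin{equation}\label{eq:ev}
\cY(P_1)/\langle\theta_0\rangle\xrightarrow{\ \sim\ }\F_p^{P_2}.
\end{equation}
Choose any uniformizers at $P_2$, and put $P=P_1\cup P_2$. All the lines $\langle\varpi_\ell\rangle$ are isotropic, because the primes of $P$ split in $F$.

(a) The $b_j$ are trivial above $P_2$, so they lie in $\cX$. For $\chi\in\cX$, only the places in $\Sigma$ contribute to reciprocity for $(\chi,b_j)$. So the image of $\chi$ in $H_\Sigma$ lies in $W^\perp=W$.

(b) Let $\chi\in\cY(P)$. Only $P_2$ contributes to reciprocity between $\chi$ and an element of $\cY(P_1)$. The surjectivity of \eqref{eq:ev} shows that $\chi$ is unramified at $P_2$, hence trivial there. The injectivity then shows that $\chi\in\langle\theta_0\rangle$. Thus $\cY(P)=\langle\theta_0\rangle$.

Let $L/F$ be the elementary abelian extension cut out by the elements of $\cX$ that are trivial above $S$. It contains $F'$ and is a finite Galois $p$-extension of $k$. It is split at $S$ and unramified outside $P$, and its completions at $\ell\in P$ lie in $k_\ell(\varpi_\ell^{1/p})$. So $\Hom(\Gal(L/k),\F_p)\subset\cY(P)$ has dimension one, and $\Gal(L/k)$ is cyclic. Hence $[L:F]\le p$ and $L=F'$.
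\end{proof}

\section{Proof of Theorem \ref{C}}\label{sec:C}

Choose the coordinate on $\PP^1$ so that $a_1=0$ and $\infty$ is not a branch point. Note that $r\ge2$. Put $U=\PP^1\smallsetminus\{a_1,\dots,a_r\}$. The base point $\infty$ gives a decomposition
\[
\Pi:=\pi_1(U)=\Pb\rtimes G_K,
\]
where $\Pb=\pi_1(U_\Kb)$ is free profinite of rank $r-1$. Let
\[
R=\ker\bigl(\Z[C_\infty(\Kb)]\to\Z[D_\infty(\Kb)]\bigr).
\]
By (T1), $\Pi$ acts on $R$ through a group of order $p^e$ for some $e$. Let $\gamma\in\Pb$ generate an inertia group at $a_1$. By (T3), $\gamma$ has equally many orbits on the two fibres, so $R^\gamma=0$.

A point $t\in U(k)$ gives a section $G_k\to\Pi$, which turns $R$ into a $G_k$-module $R_t$. For any abelian variety $B/K$ put
\[
\rho_B(t):=\rk\,(B(\Kb)\otimes R_t)^{G_k}=\rk B(C_t)-\rk B(D_t).
\]
This is additive in $B$ and invariant under $K$-isogeny.

\subsection*{Step 0. The rank of $X$ grows}

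Define $j:C\to X$ by $j(z)=[z-\sigma z]$. It takes values in $X$ because $\sigma$ has a fixed point, and it is non-constant because its image generates $X$. Since $\sum_i j(\sigma^iz)=0$, the element $\sum_{z\in C_t(\Kb)}j(z)\otimes[z]$ lies in $(X(\Kb)\otimes R_t)^{G_k}$. By Northcott's theorem, $X$ has only finitely many torsion points of bounded degree. So for each $k$ we have $\rho_X(t)>0$ for all but finitely many $t\in U(k)$.

It remains to find $k$ and infinitely many $t\in U(k)$ with $\rho_B(t)=0$.

\subsection*{Step 1. The depth of the descent}

Let $\cB$ be the $K$-isogeny class of $B$. All its members satisfy the hypotheses of the theorem. For $B\in\cB$ put
\[
T=T_pB\otimes R,\qquad\cH=H^1(\Pb,T).
\]
Since $\Pb$ is free of finite rank, $\cH$ is a finitely generated $\Z_p$-module, and $H^1(\Pb,T/p^n)=\cH/p^n$ for all $n$.

Let $g_0\in G_K$ be a Frobenius element at $\p$. If $C^\circ\subset C$ is the preimage of $U$, then
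\[
\cH\otimes\Q=V_pB\otimes(1-\sigma)H^1(C^\circ_\Kb,\Q_p).
\]
This contains $V_pB\otimes(V_pX)^\vee$, on which $g_0$ has no eigenvalue $1$, by the hypothesis at $\p$ and (R2). The quotient embeds in the tensor product of $V_pB(-1)$ with a permutation representation. There the eigenvalues of $g_0$ have complex absolute value $(\#\F_\p)^{-1/2}$. Hence $\cH/(g_0-1)\cH$ is finite.

The group $\Pi$ acts unipotently on $T/p$. By (T2) and Kummer theory, $G_K$ acts trivially on $H^1(\Pb,\F_p)$. So $G_K$ acts unipotently on $\cH/p$, and through a pro-$p$ group on $\cH$. Let $g$ be the pro-$p$ component of $g_0$ in the procyclic group it generates. Then $g$ acts on $\cH$ as $g_0$ does. Fix $n$ such that
\begin{equation}\label{eq:n}
p^n>\#\bigl(T/(\gamma-1)T\bigr)\cdot\#\bigl(\cH/(g-1)\cH\bigr)\qquad\text{for every }B\in\cB,
\end{equation}
and put $M=T/p^nT=B[p^n]\otimes R$.

\subsection*{Step 2. A cover that carries all geometric cocycles}

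Choose a quotient $\Gamma$ of $\Pb$ by a characteristic open subgroup of $p$-power index, so large that the following factor through it: the action on $R$, all homomorphisms $\Pb\to\F_p$, and all cocycles $\Pb\to M$ for every $B\in\cB$. This is possible because these amount to finitely many homomorphisms to finite $p$-groups. Then $\#Z^1(\Gamma,M)=\#M^{r-1}$.

Suppose that $\gamma_i\in\Gamma$ generates some inertia group above $a_i$, for $2\le i\le r$. These elements generate the Frattini quotient of $\Gamma$, so they generate $\Gamma$. By counting, the map
\begin{equation}\label{eq:free}
Z^1(\Gamma,M)\to M^{r-1},\qquad\alpha\mapsto(\alpha(\gamma_2),\dots,\alpha(\gamma_r))
\end{equation}
is bijective.

Choose a finite Galois extension $\Omega/K$ containing $\sqrt{-1}$ such that $G_\Omega$ acts trivially on $\Gamma$, on $R$, and on $B[p^{n+e}]$ for every $B\in\cB$. Then $\Pi$ acts on $M$ through its quotient $\Gamma\rtimes\Gal(\Omega/K)$. This quotient defines a geometrically connected $\Gamma$-cover $Y\to\PP^1_\Omega$ that is completely split above $\infty$. It dominates the Kummer cover given by $(t/(t-a_2))^{1/p}$, since this holds geometrically and that cover is also split above $\infty$. Enlarge $\Omega$ so that all points of $Y$ above the $a_i$ are $\Omega$-rational.

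\subsection*{Step 3. The field $k$}

Let $q$ be the order of $g$ in $\Gal(\Omega/K)$. It is a power of $p$. Let $\Omega'$ be the compositum of $\Omega$ with a cyclic extension of $K$ of degree $pq$ that is linearly disjoint from $\Omega$. Let $k_0\subset\Omega'$ be the fixed field of an element that restricts to $g$ on $\Omega$ and to a generator on the cyclic extension. Then $\Omega'/k_0$ is cyclic of degree $pq$.

Choose a finite set $S$ of places of $K$, containing those above $p$ and $\infty$, such that outside $S$:
\begin{itemize}
\item $B$ has good reduction, and $\Omega'/K$ is unramified;
\item the $a_i$ are integral and pairwise incongruent;
\item $Y\to\PP^1$ extends to a $\Gamma$-cover of smooth projective relative curves, \'etale away from the sections $a_i$, and the points above the $a_i$ extend to disjoint sections.
\end{itemize}
We also write $S$ for the set of places above $S$ in any extension of $K$.

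By Lemma \ref{lem:bal} we may replace $B$ by a member of $\cB$ for which $\Lambda=\Lambda(B)\subset H\otimes V$ is balanced. Here $V=B[p]$ and $H=\bigoplus_{w\mid S}H^1(\Omega'_w)$. Give $H$ the sum of the Hilbert pairings, and take $m$ and $W\subset H^m$ from Lemma \ref{lem:lag}.

By weak approximation and Krasner's lemma there is an extension $k/k_0$ of degree $mpq$ with
\[
k\otimes_{k_0}k_{0,v}\cong(\Omega'\otimes_{k_0}k_{0,v})^m\qquad\text{for all places $v$ of $k_0$ above }S.
\]
We also require $k/k_0$ to be totally ramified at some prime outside $S$, so that it is linearly disjoint from $\Omega'$. Put $F=k\Omega$ and $F'=k\Omega'$. Then $F'/k$ is cyclic of degree $pq$, we have $[F':F]=p$, and $\Delta=\Gal(F/k)$ is identified with $\langle g\rangle\subset\Gal(\Omega/K)$.

The completions of $k$ above $S$ are $m$ copies of the completions of $\Omega'$ above $S$. Each identification $k_v\cong\Omega'_w$ gives a $k$-embedding $F'\to k_v$. So $k$ is totally imaginary, and $F'/k$ is completely split at $S$ and everywhere unramified. These embeddings also single out a set $\Sigma$ of places of $F$, one above each place of $k$ in $S$. They identify $H_\Sigma$ with $H^m$, and the sum of the Kummer images of $B$ at $\Sigma$ with $\Lambda^m$.

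Apply Proposition \ref{prop:aux} to $W$. We obtain $P$, the $\varpi_\ell$, and $\cX$.

\subsection*{Step 4. The point $t$}

Choose a prime $\fa\notin S\cup P$ of $k$ that is inert in $F'$, with a uniformizer $\varpi_\fa$. Apply (R1) to the set of finite places in $S\cup P\cup\{\fa\}$, asking that $(x,y)$ be close to
\[
(1,0)\ \text{ at }S,\qquad(-a_2\varpi_\ell,1)\ \text{ at }\ell\in P,\qquad(\varpi_\fa,0)\ \text{ at }\fa.
\]
Put $t=x/y$. By shrinking the open sets we obtain infinitely many such $t$. There are distinct primes $\q_1,\dots,\q_r$ outside $S\cup P\cup\{\fa\}$ with
\[
(x)=\fa\,\q_1\prod_{\ell\in P}\ell,\qquad(x-a_iy)=\fa\,\q_i\quad(2\le i\le r).
\]
The extension $F'/k$ is abelian, unramified, and split at $P$. So the Frobenius of each $\q_i$ is the inverse of that of $\fa$. Thus \emph{every $\q_i$ is inert in $F'$}. We write $\q_i$ also for the unique prime of $F$ above it.

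The element $t-a_i$ has valuation $1$ at $\q_i$, and $t-a_1=t$ has valuation $1$ at each $\ell\in P$. At no other place outside $S$ is $t$ congruent to a branch point. The element
\[
\varpi=t/(t-a_2)
\]
is a uniformizer at $\q_1$, and has the same class as $\varpi_\ell$ at each $\ell\in P$.

\begin{claim}
Let $\bar c\in\Hom(G_F,V)=H^1(F)\otimes V$. Suppose that $\bar c$
\begin{enumerate}
\item[(1)] lies in the Kummer image of $B$ at every place above $S$;
\item[(2)] lies in $\langle\varpi\rangle\otimes V$ at every place above $P\cup\{\q_1\}$;
\item[(3)] is unramified at all other places.
\end{enumerate}
Then $\bar c=0$.
\end{claim}

\begin{proof}
The character $\theta$ cutting out $F'/F$ is everywhere unramified, trivial above $S\cup P$, and non-trivial at $\q_1$. Reciprocity between $\theta$ and the coordinates of $\bar c$ shows that $\bar c$ is unramified at $\q_1$. By (2) it is then trivial at $\q_1$. In particular $\bar c\in\cX\otimes V$.

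By (1) and Proposition \ref{prop:aux}(a), the localization of $\bar c$ at $\Sigma$ lies in $\Lambda^m\cap(W\otimes V)=0$. Conditions (1)--(3) are preserved by the natural action of $\Delta$ on $H^1(F,B[p])$. Applying the same argument to the conjugates of $\bar c$, we see that $\bar c$ is trivial at all places above $S$. By Proposition \ref{prop:aux}(b), $\bar c\in\theta\otimes V$. Since $\bar c$ is trivial at $\q_1$ and $\theta$ is not, $\bar c=0$.
\end{proof}

Let $\varphi:G_k\to\Gamma\rtimes\langle g\rangle$ be induced by the section at $t$. Its restriction $G_F\to\Gamma$ describes the Galois action on the fibre $Y_t$. For a place $w$ of $F$, write $I_w\subset G_w$ for inertia and decomposition groups. Then:
\begin{enumerate}
\item[(S1)] If $w\mid S$, then $\varphi(G_w)=1$.
\item[(S2)] If $w\nmid S$ and $t$ is not congruent to any $a_i$ at $w$, then $\varphi(I_w)=1$.
\item[(S3)] If $w\nmid S$ and $t-a_i$ has valuation $1$ at $w$, then $\varphi(G_w)=\varphi(I_w)$ is an inertia group of $\Gamma$ above $a_i$.
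\end{enumerate}
Indeed, (S1) holds once $t$ is close enough to $\infty$, because $Y_\infty$ is split and the infinite places are complex. Statement (S2) follows from \'etaleness. For (S3), a point of $Y_t$ is congruent to a unique point $y_0$ above $a_i$. As $y_0$ is rational, $\varphi(G_w)$ lies in its stabilizer, of order $d$ say. Near the section $y_0$, the function $t-a_i$ is a unit times a $d$-th power. Hence $d$ divides $\#\varphi(I_w)$, which gives (S3).

For $2\le i\le r$, let $\tau_i\in I_{\q_i}\subset G_F$ lift a generator of tame inertia. By (S3), the elements $\gamma_i=\varphi(\tau_i)$ are as in \eqref{eq:free}. In particular $\varphi$ is surjective.

\subsection*{Step 5. Every Kummer class is geometric}

Let $\mathcal M=(B(\Kb)\otimes R_t)^{G_k}$. An element of $\mathcal M$, together with a compatible system of $p$-power division points, defines a cocycle $\tilde c:G_k\to T$. Let $c:G_k\to M$ be its reduction. By \eqref{eq:free} there is $\alpha\in Z^1(\Gamma,M)$ with $\alpha(\gamma_i)=c(\tau_i)$ for $2\le i\le r$. We show that the cocycle
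\[
c'=c-\alpha\circ\varphi:\ G_F\to M=T_pB\otimes(R/p^n)
\]
is identically zero.

Suppose not. The group $G_F$ acts on $M$ through the action of $\Gamma$ on $R/p^n$. Let $R'\ne0$ be a minimal $\Gamma$-submodule of $R/p^n$ such that $c'$ takes values in $T_pB\otimes R'$. Since $\Gamma$ is a $p$-group, there is a non-zero invariant homomorphism $\lambda:R'\to\F_p$. Then
\[
\bar c=(1\otimes\lambda)\circ c':\ G_F\to V
\]
is a homomorphism, and it is non-zero by the minimality of $R'$. We check the three conditions of the Claim.

\smallskip
(1) Let $w\mid S$. By (S1), $G_w$ acts trivially on $R$, and $c'=c$ on $G_w$. Choose a basis of $R\otimes\Z_p$ adapted to $R'$, so that
\[
T_pB\otimes R'=\bigoplus_jB[p^{n_j}]\subset\bigoplus_jB[p^n]=M.
\]
On $G_w$, the $j$-th component of $c$ is $h\mapsto hQ_j-Q_j$ for some $Q_j\in B(\overline F_w)$. On each non-zero summand, $1\otimes\lambda$ is multiplication by an integer $\lambda_jp^{n_j-1}$. So on $G_w$ we have $\bar c(h)=hQ-Q$ with $Q=\sum_{n_j>0}\lambda_jp^{n_j-1}Q_j$. This is a Kummer class.

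\smallskip
(2) Let $w$ lie above $P\cup\{\q_1\}$. By (S3), $I_w$ acts on $T$ through a conjugate of $\langle\gamma\rangle$. This is a group of order dividing $p^e$ with no non-zero fixed vector. As $w\nmid p$, it follows that $H^0(I_w,T\otimes\Q)=H^1(I_w,T\otimes\Q)=0$, and hence $H^1(G_w,T\otimes\Q)=0$. So on $G_w$ we have $\tilde c(h)=(h-1)\beta$ for some $\beta\in T\otimes\Q$. Summing the relations $(h-1)\beta\in T$ over the image of $I_w$ gives $p^e\beta\in T$.

An element $h\in G_w\cap\ker\varphi$ acts trivially on $T/p^{n+e}$. Therefore $\tilde c(h)\in p^nT$, so $c(h)=0$ and $\bar c(h)=0$. Thus $\bar c|_{G_w}$ factors through the cyclic group $\varphi(G_w)$. The Kummer character of $\varpi$ factors through $\varphi$ by Step 2, and it is non-trivial at $w$. So it spans $\Hom(\varphi(G_w),\F_p)$, which gives (2).

\smallskip
(3) For $i\ge2$ we have $\bar c(\tau_i)=0$. So $\bar c$ is unramified at $\q_i$; here we use that $F$ has only one prime above $\q_i$. At the remaining places, $\varphi$ is unramified by (S2), $B$ has good reduction, and the residue characteristic is not $p$. So $c$ and $\alpha\circ\varphi$ both vanish on inertia.

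\smallskip
The Claim now gives $\bar c=0$, a contradiction. Hence $c'=0$.

\subsection*{Step 6. Counting}

By Step 5, $c$ vanishes on $\ker\varphi\subset G_F$. So the injective Kummer map $\mathcal M/p^n\to H^1(k,M)$ lands in the subgroup $H^1(\Gamma\rtimes\langle g\rangle,M)$. Inflation-restriction gives
\[
\#(\mathcal M/p^n)\le\#H^1(\langle g\rangle,M^\Gamma)\cdot\#H^1(\Gamma,M)^g\le\#M^\Gamma\cdot\#(\cH/p^n)^g.
\]
An endomorphism of a finite abelian group has kernel and cokernel of the same order. Hence
\[
\#M^\Gamma\le\#\bigl(T/(\gamma-1)T\bigr),\qquad\#(\cH/p^n)^g\le\#\bigl(\cH/(g-1)\cH\bigr).
\]
By \eqref{eq:n}, $\#(\mathcal M/p^n)<p^n$. The group $\mathcal M$ is finitely generated, so it has rank zero. Thus $\rho_B(t)=0$, and Theorem \ref{C} is proved.\qed

\section{Proof of Theorem \ref{B}}

\begin{lem}\label{lem:prym}
Let $A$ be a principally polarized abelian threefold over $\Kb$, and let $\ell$ be a prime. For some $j$ there is a maximal isotropic subgroup $N\subset A[\ell^j]$ with the following property. For every isogeny $A'\to A/N$ of degree $2$, the variety $A'$, with the pull-back of the principal polarization of $A/N$, is the Prym variety of a double cover of a genus one curve branched at six points.
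\end{lem}

\begin{proof}
By (R5), these Prym varieties contain a dense open subset of the moduli space of $(1,1,2)$-polarized threefolds. Passing to a double cover defines a correspondence, with finite fibres in both directions, between that space and the moduli space of principally polarized threefolds. So the principally polarized threefolds all of whose double covers are such Prym varieties contain a dense open set. The varieties $A/N$ are Zariski dense, because $\mathrm{Sp}_6(\Z[1/\ell])$ is dense in $\mathrm{Sp}_6(\mathbb R)$.
\end{proof}

Every simple factor of $A_\Kb$ is isogenous to the Prym variety of a $p$-tower over some number field:
\begin{itemize}
\item For the Jacobian of a curve $C:y^p=f(x)$, take $D=\PP^1$. This covers elliptic curves. It also covers simple abelian surfaces, which are isogenous to Jacobians of genus two curves.
\item A threefold is isogenous to a principally polarized one. By Lemma \ref{lem:prym} it is isogenous to the Prym variety of a double cover $C\to D$ with $D$ of genus one. Take a map $D\to\PP^1$ of degree $2$ whose poles are two of the branch points of $C\to D$. Then (T3) holds with $a_1=\infty$.
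\end{itemize}
In both cases (T2) holds over a large enough field.

The hypotheses of Theorem \ref{B} persist when $K$ is enlarged. Fix a simple factor $X$ of $A_\Kb$. After enlarging $K$, we may assume that $X$ is the Prym variety of a $p$-tower over $K$, and that there are $K$-isogenies
\[
A\sim X^a\times A',\qquad B\sim X^b\times B',
\]
where $\Hom_\Kb(X,A')=\Hom_\Kb(X,B')=0$ and $B'[p]$ is rational. By (R3), Theorem \ref{C} applies to $X$ and $B'$. It gives $k$ and $t$ with $\rho_X(t)>0$ and $\rho_{B'}(t)=0$. Either hypothesis of Theorem \ref{B} implies $\rho_A(t)\le\rho_B(t)$. Therefore
\[
a\,\rho_X(t)\le\rho_A(t)\le\rho_B(t)=b\,\rho_X(t),
\]
and $a\le b$. This holds for every simple factor $X$, which proves (ii).

In case (i) we obtain $B\sim A\times B''$ over some number field. By \eqref{eq:Z}, $B''$ has rank zero over all finite extensions of that field. A non-zero abelian variety has algebraic points of infinite order, so $B''=0$.\qed

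\section{Proof of Theorem \ref{A}}

It remains to separate $A$ from its twists. For this we must construct a tower over a field that does not trivialize the twist. Call $g\in G_K$ a \emph{$p$-element} if it topologically generates a pro-$p$ group, and write $K_g\subset\Kb$ for its fixed field. The next lemma is a variant of Belyi's trick for making branch points rational.

\begin{lem}\label{lem:belyi}
Let $g$ be a $2$-element, and let $C\to D$ be a double cover over $K_g$, with $D$ of genus at most one. Suppose that the $g$-orbits of branch points have size at most $4$, and that some pair $\{b_1,b_2\}$ of distinct branch points is $g$-stable. Then $C\to D$ extends to a $2$-tower over $K_g$.
\end{lem}

\begin{proof}
By Riemann--Roch there is a map $D\to\PP^1$ over $K_g$ with polar divisor $b_1+b_2$. It has at most four branch points. So the set $Z$ of finite branch points of $C\to\PP^1$ has $g$-orbits of size $1$, $2$ or $4$.

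It suffices to find a composite of polynomials $(x-b)^2$, with $b\in K_g$, that maps $Z$ into $K_g$. Indeed, such a composite has $K_g$-rational branch points, and its only pole is $\infty$. Also, the Galois closure of a tower of quadratic extensions has $2$-power degree. So composing gives a $2$-tower with $a_1=\infty$.

These polynomials never enlarge an orbit, so it suffices to shrink one orbit at a time. For an orbit $\{z_1,z_2\}$, take $b=(z_1+z_2)/2$. Now consider an orbit $z_i=g^iz$ of size $4$. If $z_1+z_3=z_2+z_4$, take $b=(z_1+z_3)/2$. Otherwise, first take
\[
b=\frac{z_1^2+z_3^2-z_2^2-z_4^2}{2(z_1+z_3-z_2-z_4)}\in K_g.
\]
The images of the $z_i$ then satisfy that equality.
\end{proof}

Let $A$ be as in Theorem \ref{A}. Suppose that $B$ satisfies \eqref{eq:Z} but is not $K$-isogenous to $A$. By Theorem \ref{B}, the space $\Hom_\Kb(A,B)\otimes\Q$ is one-dimensional over the field $\mathcal E=\End_\Kb(A)\otimes\Q$, which is $\Q$ or imaginary quadratic. In the second case we may replace $K$ by $K\mathcal E$: by Hilbert's Theorem 90, $A$ and $B$ remain non-isogenous. Now $G_K$ acts on this space through a non-trivial character $\psi$, with values in the roots of unity of $\mathcal E$.

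\begin{claim}
For some $p\in\{2,3\}$ there are a $p$-element $g$ with $\psi(g)\ne1$ and a $p$-tower over $K_g$ whose Prym variety is $K_g$-isogenous to $A$.
\end{claim}

\begin{proof}
\emph{Case (i).} If $\psi$ has even order, choose a $2$-element $g$ with $\psi(g)\ne1$. It fixes a point of order $2$ as well as the origin. So Lemma \ref{lem:belyi} applies to $A\to A/\{\pm1\}$.

Otherwise $\psi$ has order $3$, and $\mathcal E=\Q(\mu_3)\subset K$. Then $A$ is $K$-isogenous to a curve $C:x^3=y^2-b$. Choose a $3$-element $g$ with $\psi(g)\ne1$. The map $y:C\to D=\PP^1$ is a cyclic cubic cover, branched at $\infty$ and at $\pm\sqrt b\in K_g$. It is a $3$-tower whose Prym variety is $\Jac(C)$.

\smallskip
\emph{Case (iii).} Here $\psi$ is quadratic. Either it is non-trivial over the splitting field of $f$, or $\Gal(f)=S_d$ and $\psi$ is the sign character. So there is a $2$-element $g$ with $\psi(g)=-1$ that acts on the roots of $f$ trivially or as a transposition. Apply Lemma \ref{lem:belyi} to the hyperelliptic cover.

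\smallskip
\emph{Case (ii).} Again $\psi$ is quadratic. Apply (R6) over the field cut out by $\psi$. For a large prime $\ell$, the groups $\ker\psi$ and $G_K$ then have the same image in $\mathrm{GSp}(T_\ell A)$. So there is a $2$-element $g$ with $\psi(g)=-1$ that acts trivially on $T_\ell A$. It fixes $\mu_\ell$, so it is not a complex conjugation. Hence it has infinite order, and $\Gal(\Kb/K_g)\cong\Z_2$.

We now find a double cover $C\to D$ over $\Kb$ that is branched at six points, has $D$ of genus at most one, has Prym variety isogenous to $A$, and is isomorphic to its $g$-conjugate. If $\dim A=2$, then $A_\Kb$ is the Jacobian of a genus two curve. We take its hyperelliptic cover and use Torelli's theorem. If $\dim A=3$, take $N$ as in Lemma \ref{lem:prym}. The principally polarized variety $A/N$ is defined over $K_g$. The $2$-element $g$ fixes one of its $63$ double covers $A'$. We take the cover $C\to D$ whose Prym variety is $A'$, and use the injectivity in (R5).

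The cover $C\to D$ has a finite automorphism group. Every profinite extension of $\Z_2$ by a finite group splits, so by Weil descent the cover has a model over $K_g$. Since $\End_\Kb(A)=\Z$, the Prym variety of this model is $K_g$-isogenous to a quadratic twist of $A$. The covering involution acts as $-1$ on the Prym variety. So after twisting $C$ by this involution, we may assume that the Prym variety is $K_g$-isogenous to $A$ itself.

Finally, the $g$-orbits on the six branch points have size at most $4$, and $g$ stabilizes one of the $15$ pairs. So Lemma \ref{lem:belyi} applies.
\end{proof}

The tower and the isogeny in the Claim are defined over a finite extension $K'$ of $K$ inside $K_g$. Enlarge $K'$ within $K_g$ so that we have a $p$-tower over $K'$ and $g$ generates $\Gal(K'(B[p])/K')$. This group is then a $p$-group. Since $\psi(g)\ne1$, the varieties $A$ and $B$ are not $K'$-isogenous.

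There is a prime $\p\nmid p$ of $K'$ of good reduction with $\Hom_{\F_\p}(A_\p,B_\p)=0$. For elliptic curves this follows from (R2). In cases (ii) and (iii) we have $V_2B=V_2A\otimes\psi$. By (R6), the elements $h\in G_{K'}$ with $\psi(h)=-1$ have Zariski dense image in $\mathrm{GSp}(V_2A)$. So for one of them, $h$ and $-h$ have no common eigenvalue on $V_2A$. These conditions on $h$ are open and invariant under conjugation. The Chebotarev theorem and (R2) now give $\p$.

Theorem \ref{C}, applied over $K'$, gives $k$ and $t$ with $\rho_A(t)>0=\rho_B(t)$. This contradicts \eqref{eq:Z}.\qed

\begin{thebibliography}{99}

\bibitem{Be} J. Bell, \emph{Non-isomorphic abelian varieties with the same arithmetic}, arXiv:2502.02254.

\bibitem{Ch} C.-H. Chiu, \emph{Strong Selmer companion elliptic curves}, J. Number Theory 217 (2020).

\bibitem{DW} H. Derksen and J. Weyman, \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. 13 (2000).

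\bibitem{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem{HP} C. Hall and A. Perucca, \emph{Characterizing abelian varieties by the reductions of the Mordell--Weil group}, arXiv:1109.6287.

\bibitem{Ik} A. Ikeda, \emph{Global Prym--Torelli theorem for double coverings of elliptic curves}, Algebr. Geom. 7 (2020); arXiv:1812.07837.

\bibitem{IQS} G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, \emph{Non-commutative Edmonds' problem and matrix semi-invariants}, Comput. Complexity 26 (2017).

\bibitem{Kai} W. Kai, \emph{Linear patterns of prime elements in number fields}, arXiv:2306.16983.

\bibitem{KL} C. Khare and M. Larsen, \emph{Abelian varieties with isogenous reductions}, C. R. Math. 358 (2020), 1085--1089.

\bibitem{Ki} A. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).

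\bibitem{KP} P. Koymans and C. Pagano, \emph{Hilbert's tenth problem via additive combinatorics}, arXiv:2412.01768.

\bibitem{MR10} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. 181 (2010), 541--575.

\bibitem{MR15} B. Mazur and K. Rubin, \emph{Selmer companion curves}, Trans. Amer. Math. Soc. 367 (2015); arXiv:1203.0620.

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem{OA} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, September 2026, github.com/openai/math.

\bibitem{Se} J.-P. Serre, \emph{Lettre \`a Marie-France Vign\'eras du 10/2/1986}, \OE uvres IV, no. 137, Springer, 2000.

\bibitem{Ta} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966).

\bibitem{Yu} M. Yu, \emph{$2$-Selmer near-companion curves}, arXiv:1610.01195.

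\bibitem{Za85} Yu. G. Zarhin, \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. 79 (1985).

\bibitem{Za02} Yu. G. Zarhin, \emph{Very simple $2$-adic representations and hyperelliptic Jacobians}, Mosc. Math. J. 2 (2002); arXiv:math/0109014.

\bibitem{ZP} Yu. G. Zarhin and A. N. Parshin, \emph{Finiteness problems in Diophantine geometry}, Amer. Math. Soc. Transl. (2) 143 (1989); arXiv:0912.4325.

\bibitem{Zy} D. Zywina, \emph{Rank one elliptic curves and rank stability}, arXiv:2505.16960.

\end{thebibliography}
\end{document}
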